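# ATTRACTION OR TRANSIENCE FOR EDGE-REINFORCED WALKS IN HIGH DIMENSIONS

Claude

*Autonomous unpublished manuscript*

An edge-reinforced random walk on $\mathbb Z^d$ with nondecreasing weight $w$ is known to be attracted to a single edge when $\sum_k 1/w(k)<\infty$. We show that in high dimensions this is the only way in which the walk can fail to escape. If the series diverges and $d\ge C_0\,w(2)/w(0)$, where $C_0$ is an absolute constant, then the walk is almost surely transient, and its rescaled path converges to Brownian motion up to a time change. Nothing else is assumed about the growth or regularity of $w$. For strong reinforcement with large initial weights, in high dimensions, we also find the joint limit law of the size of the range and the position of the attracting edge.

**1. Introduction.** Let $w:\{0,1,2,\ldots\}\to(0,\infty)$. The edge-reinforced random walk (ERRW) on $\mathbb Z^d$ with weight $w$ starts at $I_0=0$ and moves according to

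$$P(I_{k+1}=y\mid I_0,\ldots,I_k)=\frac{w(X_k^{\{I_k,y\}})}{\sum_{z\sim I_k}w(X_k^{\{I_k,z\}})},\qquad y\sim I_k.$$

Here the *count* $X_k^e$ is the number of traversals of $e$ in the first $k$ steps; initial weights are absorbed into $w$. We write $\#\mathcal G_1$ for the number of vertices ever visited. Reinforcement is called *strong* if

(A0) $\quad\sum_k 1/w(k)<\infty$.

Throughout the paper we assume that

(A1) $\quad w$ is nondecreasing.

Under (A0) the walk eventually traverses one edge only. This is due to Sellke [12] on $\mathbb Z^d$, and to Limic and Tarrès [9] and Cotar and Thacker [4] on graphs of bounded degree. Cotar and Limic [3] estimated the time of attraction and proved an exponential tail bound for $\#\mathcal G_1$.

What happens when (A0) fails? On $\mathbb Z$ the walk is then recurrent, by a theorem of Davis [5]. In higher dimensions, transience has to our knowledge been proved for only two families of weights.

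The first is the linear weight $w(k)=a+k$. The walk is recurrent in every dimension for small $a$ [1, 10]. For $d\ge3$ and large $a$ it is transient [6] and diffusive [11]. The proofs of transience and diffusivity rest on an exact link with a supersymmetric sigma model, which is special to linear weights.

The second is once-reinforcement, where $w$ is constant on $\{1,2,\ldots\}$. Elboim and Kozma [7] proved transience and diffusivity for $d\ge6$ and $w(1)/w(0)$ close to 1.

Our main result answers the question for every weight, in sufficiently high dimension.

THEOREM 1. *There is an absolute constant $C_0$ such that the following holds whenever (A0) fails and $d\ge C_0\,w(2)/w(0)$.*

(a) *Almost surely, every vertex is visited finitely often.*

(b) *There are stopping times $0=\tau_0<\tau_1<\cdots$ and $\sigma>0$ such that $(N^{-1/2}I_{\tau_{\lfloor Nt\rfloor}})_{t\ge0}$ converges in law to $\sigma B$, where $B$ is standard Brownian motion in $\mathbb R^d$. Moreover, in probability,*
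$$N^{-1/2}\max_{j\le N}\ \max_{\tau_j\le k\le\tau_{j+1}}|I_k-I_{\tau_j}|\to0 .$$

Thus, for each $w$ and all large $d$, condition (A0) is exactly the boundary between attraction and transience. The theorem covers $(1+k)^\alpha$ for $0<\alpha\le1$, the superlinear weight $(2+k)\log(2+k)$, and once-reinforcement of any strength. It also gives a proof of transience for linear weights without supersymmetry. By [1, 10], the dimension has to depend on $w$. Our $C_0$ is very large (at least $10^{10}$), and we do not reach the low dimensions that [6, 7] obtain for their particular weights.

For sublinear powers the time change can be removed.

THEOREM 2. *Let $0<\alpha<1$, $d\ge C_0/(1-\alpha)$ and $w(k)=(a+k)^\alpha$, with $a$ large enough in terms of $d$ and $\alpha$. Then $(N^{-1/2}I_{\lfloor Nt\rfloor})_{t\geq0}$ converges in law to $\sigma B$ for some $\sigma>0$.*

Our estimates do not depend on the values of $w$ at large $k$, so they also describe a strongly reinforced walk up to its attraction.

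THEOREM 3. *Let $d\ge C_0$. Let the weights $w_a$ satisfy (A0), and suppose that $w_a(k)/w_a(0)\to1$ for each $k$ as $a\to\infty$; for example, $w_a(k)=(a+k)^\rho$ with $\rho>1$. Let $x_*$ be an endpoint of the attracting edge. Then there are $\lambda_a\to\infty$ such that*
$$\big(\#\mathcal G_1/\lambda_a,\ x_*/\sqrt{\lambda_a}\big)\to\big(\mathcal E,\ (dq_d)^{-1/2}B_{\mathcal E}\big)\quad\text{in law}.$$
*Here $\mathcal E$ is a mean one exponential variable independent of $B$, and $q_d$ is the probability that simple random walk never returns to its starting point.*

We use induction on scales. The idea of turning a capacity bound into many chances to escape from the past is taken from Elboim and Kozma [7], who build on Elboim and Sly [8]. Cut times of a projection were used for walks in random environment in [2]. The argument of [7] needs the walk to leave any box quickly, whatever its history, and for unbounded $w$ this is false. We therefore measure time by the number of discovered sites. The main danger is then that the walk retraces its old path while this clock hardly moves. We rule this out with a pointwise bound on an equilibrium potential (Proposition 13), applied at narrow places of the old path (Lemmas 14 and 15).

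Section 2 sets up the induction. Section 3 derives escape estimates from the induction hypothesis, and Section 4 carries out the induction step. The theorems are proved in Section 5. Below, $|\cdot|$ denotes the Euclidean norm or cardinality, $B(x,r)$ is a closed lattice ball, and intervals of indices consist of integers.

**2. Stages and cuts.** In Sections 2–4 we assume that (A0) fails.

2.1. *A coupling of restarted walks.* Fix $D\le d$ and put $b=\lfloor d/D\rfloor$. Split the first $bD$ coordinates into $D$ groups of size $b$. Let $\pi:\mathbb Z^d\to\mathbb Z^D$ sum the coordinates in each group, and set $S_k=\pi(I_k)$. Points of $\mathbb Z^D$ are called *sites*, and points of $\mathbb Z^d$ *vertices*. The law of $S$ is invariant under signed permutations of coordinates.

The range of $S$ is almost surely infinite. Indeed, at the $k$th visit to a vertex, each direction has probability at least $w(0)/(2dw(2k))$, and these numbers are not summable. By the conditional Borel–Cantelli lemma, the range of $I$ is infinite. The same lemma, applied at first visits, shows that if infinitely many vertices over some site are visited, then this also holds for the neighboring sites.

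Let $Y_0=0,Y_1,\ldots$ be the sites in order of discovery, and let $\tau_j$ be the time at which $Y_j$ is discovered. The steps between $\tau_j$ and $\tau_{j+1}$ form *stage* $j$.

Take i.i.d. triples $\omega_j=(f_j,\xi_j,U_j)$, $j\in\mathbb Z$, with independent components. Here $\xi_j$ is a uniform unit vector of $\mathbb Z^d$, $U_j$ is a sequence of independent uniform variables, and $f_j$ is Bernoulli with parameter
$$\delta=\frac{w(1)-w(0)}{w(1)+(2d-1)w(0)}.$$
*Walk $s$* starts at the origin with all counts zero, and its stages are numbered $s,s+1,\ldots$. The first step of stage $j$ is $\xi_j$, unless $j>s$ and $f_j=1$, in which case it reverses the previous step. Further steps of that stage are sampled from $U_j$ by a fixed rule that depends only on the $2d$ adjacent counts.

When a stage $j>s$ begins, one adjacent edge has count 1 and the others have count 0. So walk $s$ is an ERRW. Its quantities carry a superscript $s$, which we omit when $s=0$. Note that $Y^s_s=0$, that $|Y^s_t|\le t-s$, and that $Y_t^s$ is a function of $\omega_s,\ldots,\omega_{t-1}$.

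We call $u\in[s,t]$ a *cut* of $[s,t]$ if $S^s_k\notin\{Y^s_s,\ldots,Y^s_u\}$ for all $\tau^s_u<k\le\tau^s_t$. In particular, $t$ is always a cut of $[s,t]$.

LEMMA 4. (a) *For $s<u<t$, $u$ is a cut of $[s,t]$ if and only if $f_u=0$ and $Y^s_u+S^u_k\notin\{Y^s_s,\ldots,Y^s_u\}$ for $0<k\le\tau^u_t$.*

(b) *If $u$ is a cut of $[s,t]$, then stages $u,\ldots,t-1$ of walks $s$ and $u$ are translates of each other, with the same counts on the edges traversed. The cuts of $[s,t]$ in $[u,t]$ are then exactly the cuts of $[u,t]$.*

(c) *Let $s\le u\le v\le t$. If $u$ is a cut of $[s,t]$, it is a cut of $[s,v]$. The converse holds if $v$ is a cut of $[s,t]$.*

PROOF. Every edge traversed by time $\tau_u^s$ has both endpoints over $\{Y^s_s,\ldots,Y^s_u\}$. So, if $f_u=0$, the two walks make the same first step in stage $u$. After that they see the same counts and make the same steps until walk $s$ is next in this set. If $f_u=1$, walk $s$ steps back into the set at once. This gives (a) and (b). Part (c) follows from the definition. □

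2.2. *The induction hypothesis.* Let $D\ge D_0$, where $D_0\ge10^{10}$ is an absolute constant chosen in Lemma 8, and put
$$\varepsilon=10^{-5},\qquad\gamma=\varepsilon D,\qquad\kappa=D/20,\qquad\beta=D/40 .$$
In Sections 2–4, constants $c,C$ depend only on $D$. A vertex $x$ is *light* at a given time if
$$\sum_{e\ni x}w(X^e)+\max_{e\ni x}w(X^e+1)\le4dw(0).$$
A site is light if all vertices over it are. By (A1), whatever is light was light at all earlier times.

DEFINITION 5. The walk is *$k$-admissible*, for $k\ge2$, if two conditions hold. First, the law of $(S_0,\ldots,S_k)$ is within $1/k$ in total variation of that of simple random walk on $\mathbb Z^D$. Second, with probability at least $1-1/k$ all vertices are light at time $k$.

For an admissible walk, unvisited sites are light and $w(1)\le 2dw(0)$, so $\delta\le1/2$. The next definition involves constants $K_0$ and $K_1$, to be chosen.

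DEFINITION 6. A cut $u$ of $[s,t]$ is a *gate* of $[s,t]$ if:

(G1) $|Y^s_j-Y^s_i|\ge(j-i)^\varepsilon$ whenever $s\le i\le u\le j\le t$ and $j-i\ge K_0$;

(G2) the sites $Y^s_i$ with $i\in[s,t]$ and $|i-u|\le K_1$ are light at time $\tau^s_t$.

At scale $n$, a *window* is a set of $n$ consecutive integers. Put $p_n=0.99+n^{-1/2}$. An index $s$ is *defective* if some window in $[s,s+10n^2]$ contains fewer than $p_nn$ gates of $[s,s+10n^2]$. The induction hypothesis is

$$\mathrm H(n):\qquad P(0\text{ is defective at scale }n)\le n^{-\gamma}.$$

PROPOSITION 7. *For each $D\ge D_0$ there are $K_0,K_1,n_0$ and $k$, depending only on $D$, such that every $k$-admissible walk satisfies $\mathrm H(n)$ for all $n\ge n_0$.*

The proof ends in Section 4. We begin with the base of the induction.

LEMMA 8. *There are $K_0$ and $n_0$ such that, for any $n_1$ and $K_1$, $\mathrm H(n)$ holds for $n_0\le n\le n_1$ provided that the walk is $k$-admissible with $k$ large enough.*

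PROOF. First let $S$ be simple random walk, observed on $[0,20n^2]$. Call a pair of times $i<j$ bad if $S_i=S_j$, or if $j-i\ge K_0$ and $|S_j-S_i|<(j-i)^\varepsilon$. Call a time good if it lies in $[i,j]$ for no bad pair.

It is standard that $\sum_{l\ge1}(l+1)P(S_l=0)\to0$ as $D\to\infty$. Also $P(|S_l|\le l^\varepsilon)\le Cl^{-D/3}$. Choose $D_0$, and then $K_0$, so that each time is good with probability at least $0.999$.

A bad pair with $j-i>\sqrt n$ exists with probability at most $Cn^{4-D/6}$. If such pairs are ignored, goodness has dependence range $2\sqrt n$. Apply Hoeffding's inequality along residue classes. For large $n$, with probability at least $1-n^{-\gamma}/2$, any $n$ consecutive times then include at least $0.995n$ good ones.

Good times are discovery times, so on this event $\tau_{10n^2}\le20n^2$. Since $\tau_j-\tau_i\ge j-i$, every window contains at least $0.995n$ cuts satisfying (G1). Admissibility transfers this to the ERRW and supplies (G2). □

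**3. Escape estimates.** From $\mathrm H(n)$ this section uses only the density of cuts. Its constants therefore do not depend on $K_1$. We enlarge $n_0$ and $k$ when necessary.

3.1. *Some preliminary estimates.* An interval $[u,v]$ is *$n$-tame* if, for each $s\in[u,v]$, every window in $[s,v]$ contains more than $n/2$ cuts of $[s,v]$. This event depends only on $\omega_u,\ldots,\omega_{v-1}$. An interval is *clean* if it contains no defective index. A clean interval of length at most $10n^2$ is $n$-tame.

LEMMA 9. *Assume $\mathrm H(n)$, with $n\ge n_0$. For $n^2\le t\le10n^2$ and every site $x$,*
$$P\big([0,t]\text{ is }n\text{-tame},\ |Y_t-x|\le n^{1/8}\big)\le n^{-D/9}.$$

PROOF. Put $J=\lfloor n/3\rfloor-1$, $t_i=3ni$ for $i\le J+1$, and $t_{J+2}=t$. Define
$$V_0=Y_{t_1},\qquad V_i=Y^{t_i-n}_{t_{i+1}}-Y^{t_i-n}_{t_i},\quad1\le i\le J+1 .$$
If $[0,t]$ is tame, then $[0,t]$ and $[t_i-n,t]$ have a common cut in $[t_i-n,t_i)$. Hence $Y_t=\sum_iV_i$.

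Let $1\le i\le J$. By $\mathrm H(n)$ and averaging, there is a deterministic $j_i\in[t_i,t_i+n)$ such that the event
$$E_i=\{j_i\text{ and }j_i+1\text{ are cuts of }[t_i-n,t_{i+1}]\}$$
has probability at least $0.97$. Let $\mathcal H$ be generated by the $\omega_j$ with $j\notin\{j_1,\ldots,j_J\}$. Given $\mathcal H$, the $V_i$ are independent. On $E_i$ we have $V_i=c_i+\pi(\xi_{j_i})$, where $c_i$ is $\mathcal H$-measurable.

The events $\{P(E_i\mid\mathcal H)\ge0.9\}$ have probability at least $0.7$, and those with even $i$ are independent. So at least $J/10$ of them occur, except with probability $e^{-cn}$.

Consider such an $i$. Each unit vector $z$ has $P(\pi(\xi_{j_i})=z)=p$, where $p=b/(2d)$, and $2Dp\ge0.9$. Fewer than $D/2$ unit vectors can satisfy $P(E_i,\pi(\xi_{j_i})=z\mid\mathcal H)<p/2$. Hence there is a set $\Gamma_i$ of at least $D/2$ axes along which both neighbors of $c_i$ have conditional mass at least $1/(5D)$. This gives
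$$|E(e^{\mathrm i\theta\cdot V_i}\mid\mathcal H)|\le1-c\sum_{l\in\Gamma_i}\sin^2\theta_l .$$
At least $cn$ of the sets $\Gamma_i$ coincide. By Fourier inversion, each atom of $\sum_iV_i$ has mass at most $Cn^{-D/4}$. The ball contains at most $Cn^{D/8}$ sites, and the claim follows. □

Let $\Omega_t$ be the event that $[0,t]$ is $\lfloor\sqrt t\rfloor$-tame. For large $t$, $\mathrm H(\lfloor\sqrt t\rfloor)$ therefore implies

$$P(\Omega_t^c)\le t^{-\gamma/3},\qquad\sup_xP\big(\Omega_t,\ |Y_t-x|\le t^{1/17}\big)\le t^{-D/19}.\tag{1}$$

A *coincidence* in $[0,L]$ at scale $n$ is a choice of $0\le s\le i\le u<v\le j\le L$ such that $n^2\le v-u\le2n^2$, $[u,v]$ is $n$-tame, and
$$|(Y^s_u-Y^s_i)+Y^u_v+Y^v_j|\le n^{1/8}.$$
The three summands depend on disjoint sets of $\omega$'s. So under $\mathrm H(n)$,

$$P(\text{there is a coincidence in }[0,L])\le(L+1)^5n^{-D/9}.\tag{2}$$

We say that $u$ is *lasting* for walk $s$ if it is a cut of $[s,u+2n^2]$. The next lemma is deterministic.

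LEMMA 10. *Suppose that there is no coincidence in $[0,L]$, and let $0\le s\le u\le t\le L$.*

(a) *Let $v\le t$, with $n^2\le v-u\le2n^2$ and $[u,v]$ clean. Suppose that $u$ is a cut of $[s,v]$ and $v$ is a cut of $[u,t]$. Then $u$ is a cut of $[s,t]$, and $|Y^s_j-Y^s_i|>n^{1/8}$ for $s\le i\le u$ and $v\le j\le t$.*

(b) *If $u$ is lasting for walk $s$ and $[u,t)$ is clean, then $u$ is a cut of $[s,t]$.*

(c) *Let $[u,v]$ be clean, where $v$ is a cut of $[s,t]$ and $u$ is either $s$ or a cut of $[s,t]$. Then every window in $[u,v]$ contains at least $p_nn$ cuts of $[s,t]$.*

(d) *If in (c) also $L^\varepsilon\le n^{1/8}$ and $K_1\le n^2$, then every window in $[u+4n^2,v-4n^2]$ contains at least $p_nn$ gates of $[s,t]$.*

PROOF. (a) By Lemma 4, $u$ is a cut of $[u,v]$, and hence of $[u,t]$. So walk $u$ does not return to its initial site by time $\tau^u_t$. For $u<j\le v$, the site $Y^s_u+Y^u_j$ lies outside $\{Y^s_s,\ldots,Y^s_u\}$ by assumption. For $v\le j\le t$ it equals $Y^s_u+Y^u_v+Y^v_j$, which is farther than $n^{1/8}$ from that set because there is no coincidence. Now apply Lemma 4(a) and (b).

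(b) We use induction on $t-u$. The case $t\le u+2n^2$ is trivial. Otherwise choose a cut $v$ of $[u,u+10n^2]$ in $[u+n^2,u+2n^2]$. It is lasting for walk $u$, so by induction it is a cut of $[u,t]$. Apply (a).

(c) Let $u'\in[u,v]$ be either $u$ or a cut of $[s,t]$. A cut $x$ of $[u',u'+10n^2]$ with $x\le\min(u'+8n^2,v)$ is lasting for walk $u'$. By (b) it is a cut of $[u',v]$, and by Lemma 4 it is a cut of $[s,t]$.

Given a window $W\subset[u,v]$, take the largest such $u'\le\min W$. By the previous paragraph, $\min W-u'\le n$. The same paragraph, applied to $x\in W$, now gives the claim.

(d) Given the window $W$, choose a cut $u'$ of $[s,t]$ with $3n^2\le\min W-u'\le4n^2$. Let $x\in W$ be a gate of $[u',u'+10n^2]$. We have just seen that $x$ is a cut of $[s,t]$.

Condition (G1) is inherited when $i,j\in[u',u'+10n^2]$. Otherwise $[i,j]\cap[u,v]$ has length at least $3n^2$. It then contains two cuts whose distance is between $n^2$ and $2n^2$, and (a) gives $|Y^s_j-Y^s_i|>n^{1/8}\ge(j-i)^\varepsilon$.

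Finally, there is a cut $x'$ of $[s,t]$ in $(x+n^2,x+2n^2]$. Up to time $\tau^s_t$, the sites in (G2) are visited only between $\tau^s_{u'}$ and $\tau^s_{x'}$. So (G2) is inherited too. □

COROLLARY 11. *Under $\mathrm H(m)$, with $m\ge n_0$, the interval $[0,L]$ fails to be $m$-tame with probability at most $2(L+1)^5m^{-\gamma}$. If it is $m$-tame, then for $0\le s\le i\le j\le L$,*

$$|Y^s_j-Y^s_i|\le j-i+m,\qquad|Y_j-Y_s-Y^s_j|\le3m .\tag{3}$$

PROOF. The first claim follows from $\mathrm H(m)$, (2) and Lemma 10(c).

For the first inequality in (3), restart at an index $u\in[i-m,i]$ which is $s$ or a cut of $[s,L]$. The sites $Y^u_u,\ldots,Y^u_j$ form a connected set, of diameter at most $j-u$.

The second inequality follows from the first when $j\le s+m$. For larger $j$, use a common cut of $[0,L]$ and $[s,L]$ in $[s,s+m)$. □

3.2. *The equilibrium potential.* In this subsection $n$ is large, and we assume $\mathrm H(n')$ for $n_0\le n'\le2n$.

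For a unit vector $\nu\in\mathbb R^D$, let $t(h)$ be the first index $t$ with $Y_t\cdot\nu\ge h$. Define
$$Q(\nu,h)=\{t(h)\le h^{19},\ \text{and }S_l\cdot\nu\ge D^{-1/2}\text{ for }0<l\le\tau_{t(h)}\}.$$

LEMMA 12. *There is $h_0=h_0(D)$ such that $P(Q(\nu,h))\ge h^{-10}$ for all $\nu$ and all $h_0\le h\le n^{1/9}$.*

PROOF. For simple random walk the probability is at least $c/h$, even if height $h$ must be reached within $h^3$ steps. To see this, force a bounded number of initial steps along the largest coordinate of $\nu$, and then use the gambler's ruin estimate. Admissibility therefore gives the claim for $h\in[h_0,5h_0/4]$.

We now pass from $h$ to $5h/4$. Put $m=\lfloor h/20\rfloor$ and $l=\lfloor h^{18}\rfloor$. By (1), $|Y_l|\ge2Dh$ with probability at least $1/2$. A random signed permutation of the coordinates then gives $P(|Y_l\cdot\nu|\ge2h)\ge1/(4D)$.

Apply this to the independent variables $Y^{il}_{(i+1)l}$, $0\le i<\lfloor h\rfloor$, and use Corollary 11. With probability at least $2/3$, $|Y_j\cdot\nu|\ge h/2$ for some $j\le h^{19}$. By symmetry, with probability at least $1/3$ this happens and the first such $j$ has $Y_j\cdot\nu>0$.

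Let $Q'$ be this last event for walk $t(h)$. Since $t(h)$ is a stopping time for the sequence $\omega$, we have $P(Q'\mid Q(\nu,h))\ge1/3$.

Suppose that both events occur and that $[0,\lceil2h^{19}\rceil]$ is $m$-tame. By (3), $Y_j\cdot\nu$ stays above $h/2-3m\ge1$ from index $t(h)$ until it reaches $3h/2-3m\ge5h/4$. This happens by index $2h^{19}\le(5h/4)^{19}$. There is no return to the origin in the meantime, because there is a cut below $m<t(h)$. Thus
$$P(Q(\nu,5h/4))\ge\tfrac13h^{-10}-Ch^{95-\gamma}\ge(5h/4)^{-10}.\qquad\square$$

For a finite set of sites $A$ and $x\in A$, put
$$e_A(x)=P(x+S_l\notin A\text{ for }0<l\le\tau_{2n^2}),\qquad g(x)=(1+|x|)^{-\beta}.$$

PROPOSITION 13. *There is $c_*=c_*(D)\in(0,1)$ such that, whenever $|A|\le n^\kappa$ and $y\in A$,*
$$\sum_{x\in A}g(x-y)\,e_A(x)\ge c_* .$$

PROOF. Let $\ell_0$ be a large constant. Let $\ell$ be the maximum of $\ell_0$ and the largest integer $t$ with $|A\cap B(y,t)|\ge t^\kappa$. Then $\ell\le n$, the set $A_0=A\cap B(y,\ell)$ has at least $(\ell/\ell_0)^\kappa$ points, and $|A\cap B(y,t)|\le t^\kappa$ for integers $t>\ell$. Put
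$$m=\lfloor\ell^{1/4000}\rfloor,\qquad h=20m,\qquad r=\ell^{1/100}.$$

For $z\in B(y,4\ell)$, let $G_z$ be the event that $[0,3\ell]$ is $m$-tame and that, for every $t\in[\ell,2n^2]$, $\Omega_t$ occurs and $\operatorname{dist}(z+Y_t,A)>r$. At index $t$, only the points of $A\cap B(y,6t)$ matter. So Corollary 11 and (1) give

$$P(G_z^c)\le2(3\ell+1)^5m^{-\gamma}+\sum_{t\ge\ell}\big(t^{-\gamma/3}+(6t)^\kappa t^{-D/19}\big)\le\ell^{-3}.\tag{4}$$

*Step 1: many sites near $A$ allow an escape.* For $p\in B(y,3\ell)$ with $\operatorname{dist}(p,A)\le r+2m$, set
$$\phi(p)=P(\operatorname{dist}(p+Y_j,A)>r\text{ for }0\le j\le\ell).$$
Set $\phi=0$ elsewhere, and let $F=\{\phi\ge1/(8\ell)\}$.

Fix $z\in A_0$. On $G_z$, the last index $i\le3\ell$ with $\operatorname{dist}(z+Y_i,A)\le r$ is smaller than $\ell$. Choose a cut $u$ of $[0,3\ell]$ in $(i,i+m]$. By (3), $z+Y_u$ is within $r+2m$ of $A$. Also, $z+Y_u+Y^u_j$ is farther than $r$ from $A$ for $u\le j\le u+\ell$.

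For each fixed $u$, walk $u$ is independent of $Y_u$. Hence
$$\frac12\le\sum_{u=1}^{2\ell}E\,\phi(z+Y_u)\le\frac14+\sum_{u=1}^{2\ell}P(z+Y_u\in F).$$
Summing over $z\in A_0$ yields $|F|\ge|A_0|/(8\ell)$.

*Step 2: starting from $A$ itself.* Let $p\in F$, and let $x$ be a point of $A$ nearest to $p$. Write $p-x=\varrho\nu$ with $|\nu|=1$, so that $r<\varrho\le r+2m$. Put $t=t(h)$.

On $Q(\nu,h)$, for $0<l\le\tau_t$ we have $|S_l|^2\le h^{38}\le\varrho\,S_l\cdot\nu$. It follows that
$$|x+S_l-p|\le\varrho-\tfrac12S_l\cdot\nu<\varrho .$$
So $x+S$ avoids $A$ during this period, and $|x+Y_t-p|\le r-8m$.

Independently, with probability $\phi(p)$, the sites $p+Y^t_j$ with $t\le j\le t+\ell$ are all farther than $r$ from $A$. Suppose that this happens and that $G_x$ occurs. Then $x+Y_j\notin A$ for $t\le j\le t+\ell$ by (3), and for $\ell\le j\le2n^2$ by the definition of $G_x$. The tameness conditions in $G_x$ also exclude a return of $S$ to the origin between $\tau_t$ and $\tau_{2n^2}$. By Lemma 12 and (4),
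$$e_A(x)\ge\frac{h^{-10}}{8\ell}-\ell^{-3}\ge\ell^{-2}.$$

Each such $x$ lies in $B(y,4\ell)$ and arises from at most $(5r)^D$ sites $p$. So the sum in the statement is at least $c\,\ell^{\kappa-\beta-D/100-3}$, and this exponent is positive. □

Suppose that $A'\subset A$, and that every $y$ in a set $V\subset A$ satisfies $\sum_{x\in A'}g(x-y)\le c_*/2$. We have $\sum_{y\in V}g(x-y)\le C|V|^{39/40}$ for every $x$. Summing Proposition 13 over $y\in V$ therefore gives

$$\sum_{x\in A\setminus A'}e_A(x)\ge c\,|V|^{1/40}.\tag{5}$$

**4. The induction step.**

4.1. *Geometry near a gate.* Write $A_s=\{Y_0,\ldots,Y_s\}$. A site $y$ is *$s$-free* if $\sum_{x\in A_s}g(x-y)\le c_*/2$. Such a site is not in $A_s$.

Put $R(l)=K_2(1+l)^{\varepsilon/2}$, with $K_2$ so large that $2\sum_{l\ge0}R(l)^{-\beta}\le c_*/2$. For a gate $u$ of $[0,s]$, define
$$U_u^-=\bigcup_{0\le i\le u}B(Y_i,R(u-i)),\qquad U_u^+=\bigcup_{u\le j\le s}B(Y_j,R(j-u)).$$
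Every site outside $U^-_u\cup U^+_u$ is $s$-free.

A site is *$s$-open* if it is joined to an $s$-free site by a nearest neighbor path of at most $K_3$ steps, all of whose sites are light at time $\tau_s$. In particular, free sites are open.

LEMMA 14. *One can choose $K_3$ and then $K_1$, depending only on $D$, so that for every gate $u$ of $[0,s]$, each site within distance 1 of both $U_u^-$ and $U_u^+$ is $s$-open.*

PROOF. Let $z$ be such a site. Choose $i\le u$ with $|z-Y_i|\le1+R(u-i)$. If the ball around $Y_j$ in $U^+_u$ meets $B(z,K_3)$, then
$$|Y_j-Y_i|\le K_3+1+2R(j-i).$$
By (G1), $j-u\le j-i\le CK_3^{1/\varepsilon}$. The same argument applies to the balls in $U_u^-$.

So the balls that meet $B(z,K_3)$ have radii at most $CK_3^{1/2}$ and total volume at most $CK_3^{1/\varepsilon+D/2}$. At least $cK_3^D$ sites are within $K_3$ steps of $z$. For large $K_3$, one of them is therefore free.

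Now take $K_1\ge CK_3^{1/\varepsilon}$. Each site of $B(z,K_3)$ is either unvisited or covered by (G2), so it is light. □

4.2. *Four likely events.* All constants except $n_1$ and $k$ are now fixed. We take $n_1$ large, and then $k$ large enough for Lemmas 8 and 12. Let $N>n_1$, and assume $\mathrm H(n')$ for $n_0\le n'<N$. Put
$$n=\lfloor N^{1/6000}\rfloor,\qquad L=10N^2 .$$
Then $L+1\le n^{12001}$, $K_1\le n^2$, and both $L^\varepsilon$ and $R(L)+1$ are at most $n^{1/8}$. Windows, defects and lasting indices refer to scale $n$. We claim that, with probability at least $1-N^{-\gamma}$, the following four events all occur.

(E1) *There is no coincidence in $[0,L]$.*

By (2), this fails with probability at most $N^{-\gamma}/2$.

(E2) *At most $n^3$ indices in $[0,L]$ are defective.*

Otherwise there are $\lfloor n/11\rfloor$ defective indices at mutual distances greater than $10n^2$. By independence, this has probability at most $((L+1)n^{-\gamma})^{\lfloor n/11\rfloor}\le e^{-n}$.

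(E3) *For all $0\le u\le s<t\le L$, with $A=\{Y^u_u,\ldots,Y^u_t\}$,*
$$\sum_{s<j\le t}e_A(Y^u_j)\le4\,\big|\{j\in(s,t]:j\text{ is lasting for walk }u\}\big|+8n^3 .$$

Let $\chi_j$ be the indicator that $j$ is lasting for walk $u$, and put $\eta_j=E(\chi_j\mid\omega_i,\,i<j)$. Lemma 4(a) and $\delta\le1/2$ give $\eta_j\ge e_A(Y^u_j)/2$. The variable $\chi_j$ is determined by the $\omega_i$ with $i<j+2n^2$, and $E(e^{\eta_j/2-\chi_j}\mid\omega_i,\,i<j)\le1$. So along each residue class modulo $2n^2$, the sum of $\eta_j/2-\chi_j$ exceeds $n$ with probability at most $e^{-n}$. Thus (E3) fails with probability at most $2n^2(L+1)^3e^{-n}$.

(E4) *For all $0\le s<t\le L$: if $S$ visits $n^{122}$ distinct $s$-open sites during $[\tau_s,\tau_t]$, then $A_t$ contains at least $n^{121}$ $s$-free sites.*

Condition on the walk up to time $\tau_s$. For each open site, fix a self-avoiding path as in the definition. Paths whose starting sites are in the same residue class modulo $(2K_3+1)\mathbb Z^D$ are disjoint.

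Fix a class. The first contact with one of its paths, at or after time $\tau_s$, starts a trial. The trial succeeds if $S$ then runs along the rest of that path. At each vertex met during a trial, the adjacent counts differ from those at time $\tau_s$ by at most one traversal of the arrival edge. By lightness and (A1), the required step has probability at least $b/(4d)\ge1/(8D)$.

So each trial succeeds with conditional probability at least $(8D)^{-K_3}$, and it is decided by the time the next one starts. Different successes give different free sites. A visit to $n^{122}$ open sites means that some class has completed $cn^{122}$ trials. The binomial tail bound shows that (E4) fails with probability at most $(L+1)e^{-n}$.

This proves the claim. From now on we assume (E1)–(E4), and the argument is deterministic.

4.3. *Persistence of cuts.* Suppose that $v$ is lasting for walk 0, that $v'=v+n^{129}\le L$, and that $[v,v']$ is clean. By Lemma 10(b), $v$ is a cut of $[0,v']$.

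For $t\in[v',L]$, let $\psi(t)$ be the largest cut of $[0,t]$ not exceeding $v'$, or $-1$ if there is none. Then $\psi(v')=v'$. By Lemma 4(c), $v$ is a cut of $[0,t]$ whenever $\psi(t)\ge v$. The next lemma limits how much of the old path can be retraced before the next escape.

LEMMA 15. *Let $v'\le s<t\le L$ and $\psi(s)\ge v+2n^{125}$. If no index in $(s,t)$ is lasting for walk 0, then $\psi(t)\ge\psi(s)-n^{125}$.*

PROOF. Apply (E3), and then (5) with $A=A_t$ and $A'=A_s$. They show that $A_t$ contains at most $Cn^{120}$ $s$-free sites. By (E4), fewer than $n^{122}$ $s$-open sites are visited during $[\tau_s,\tau_t]$.

Apply Lemma 10(d) to $[v,\psi(s)]$. It provides $n^{122}$ gates of $[0,s]$ in $[\psi(s)-n^{125},\psi(s)-4n^2]$, at mutual distances at least $3n^2$. Suppose that $\psi(t)<\psi(s)-n^{125}$, so that none of these gates is a cut of $[0,t]$.

Let $u$ be one of them. By Lemma 10(a) and (c), $Y_s$ is farther than $n^{1/8}$ from $A_u$, so $Y_s\notin U^-_u$. But the walk visits $A_u\subset U_u^-$ during $(\tau_s,\tau_t]$. Let $z_u$ be the site it occupies just before it first enters $U^-_u$ after time $\tau_s$. If $z_u\notin U^+_u$, then $z_u$ is free. If $z_u\in U^+_u$, Lemma 14 applies. In both cases $z_u$ is $s$-open.

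It remains to show that the sites $z_u$ are distinct. Write $z_u=Y_j$, where necessarily $j>u$. Then $u$ is a cut of $[0,j]$, since the walk has not returned to $A_u$ by the time it discovers $z_u$. Choose a cut $\bar u$ of $[0,s]$ in $[u-2n^2,u-n^2]$. Lemma 10(a), applied to $[\bar u,u]$ with final index $j$, gives
$$\operatorname{dist}(z_u,A_{\bar u})>n^{1/8}.$$
For an earlier gate $u'$ in our list, $z_{u'}$ is within $R(L)+1\le n^{1/8}$ of $A_{u'}\subset A_{\bar u}$. Hence $z_{u'}\ne z_u$.

We have found $n^{122}$ distinct open sites visited during $[\tau_s,\tau_t]$, a contradiction. □

LEMMA 16. *Under the assumptions of this subsection, $v$ is a cut of $[0,L]$.*

PROOF. Put $s_0=v'$. Given $s_i<L$, let $t_i$ be the first index in $(s_i,L]$ that is lasting for walk 0. Let $s_{i+1}$ be the first defective index in $[t_i,L]$. In either case take $L$ if there is no such index.

By Lemma 10(b), $t_i$ is a cut of $[0,s_{i+1}]$, so $\psi(s_{i+1})=\psi(t_i)$. By (E2), the sequence $s_i$ reaches $L$ within $n^3+1$ steps. Repeated use of Lemma 15 gives
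$$\psi(L)\ge v+n^{129}-(n^3+1)n^{125}\ge v+2n^{125}.\qquad\square$$

PROOF OF PROPOSITION 7. Let $u<L$ be either 0 or a cut of $[0,L]$, and let $t$ be the next cut of $[0,L]$. Suppose that $t-u>n^{5400}$.

Apply (5) with $A=V=\{Y^u_u,\ldots,Y^u_t\}$ and $A'=\emptyset$, and then (E3). They show that at least $n^{134}$ indices $v\in(u,t)$ are lasting for walk $u$. By (E2), there are fewer than $n^{133}$ indices $v\in[0,L]$ for which $[v,v+n^{129}]$ is not a clean subinterval of $[0,L]$. So one of the lasting indices has such a clean interval. By Lemma 4(b) it is lasting for walk 0, and by Lemma 16 it is a cut of $[0,L]$. This contradicts the choice of $t$.

Hence the gaps between cuts of $[0,L]$ are at most $n^{5400}$. Consider a window at distance more than $2n^{5400}$ from $0$, from $L$ and from every defective index. By Lemma 10(d), it contains at least $p_nn$ gates of $[0,L]$. Therefore any $N$ consecutive indices in $[0,L]$ include at least
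$$p_n(N-n^{5404})\ge p_NN$$
gates. This proves $\mathrm H(N)$. □

**5. Transience and limit theorems.**

5.1. *Transience.*

PROOF OF THEOREM 1(a). Take $D=D_0$, and take $k$ from Proposition 7. The hypothesis gives $d\ge C_0$ and $\delta\le1/(2C_0)$. Except with probability $Ck^2/C_0$, the first $k$ steps of $I$ are $\xi_0,\ldots,\xi_{k-1}$ or steps sampled uniformly in the same way, form a self-avoiding path, and use only the first $bD$ coordinates. Indeed, at each new vertex the step is uniform except for a reversal with probability $\delta$.

On this event each vertex meets at most two edges of count 1 and none of higher count. All vertices are then light, since $3w(2)\le2dw(0)$. So the walk is $k$-admissible if $C_0$ is large.

By Proposition 7 and the Borel–Cantelli lemma, almost surely $[0,10n^2]$ has a cut in $[n,2n)$ for all large $n$. The stages $j\in[2n,10n^2)$ then avoid $A_n$. These intervals cover all large $j$, so each site is visited finitely often. □

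5.2. *Invariance principles.* Let $F^s_j$ be a function of the steps in stage $j$ of walk $s$ and of the counts of the edges traversed. Put
$$G^0_j=F^j_j,\qquad G^m_j=F^{j-m}_j-F^{j-m+1}_j\quad(m\ge1),$$
so that $F^s_j=\sum_{m\le j-s}G^m_j$. Each sequence $(G^m_j)_j$ is stationary and $m$-dependent. If $[j-m,j+1]$ and $[j-m+1,j+1]$ have a common cut not exceeding $j$, then $G^m_j=0$. So Proposition 7 gives

$$P(G^m_j\ne0)\le C(1+m)^{-\gamma}.\tag{6}$$

If $\|F^{j-m}_j\|_{2p}\le C(1+m)^q$ for all $m$, Hölder's inequality yields

$$\|G^m_j\|_p\le C(1+m)^{q-\gamma/(2p)}.\tag{7}$$

When this exponent is below $-2$, the sequence $\bar F_j=\sum_{m\geq 0}G^m_j$ is stationary and ergodic, and $\sum_{j\ge0}\|F^0_j-\bar F_j\|_p<\infty$. In the next two proofs, constants may depend on $d$ and $w$.

PROOF OF THEOREM 1(b). We first show that

$$\Big\|\max_{l\le\tau_m}|I_l|\Big\|_8\le Cm^2.\tag{8}$$

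Let $\iota$ be the identity, a sign change of one coordinate of $\mathbb Z^d$, or a transposition of two coordinates. Let $\tau^\iota_j$ be the discovery times of $\pi(\iota I)$. The pair $(\tau,\tau^\iota)$ is exchangeable, so $P(\tau^\iota_m\le\tau_m)\ge1/2$. The corresponding events for the walks $u=0,1,\ldots$ are $m$-dependent.

Let $M\ge m^2$. With probability at least $1-CM^{-\gamma}$, this event holds for a third of the indices $u\in[0,M)$, and $0.99M$ of the indices in $[0,M)$ are cuts of $[0,2M]$. Some $u$ then has both properties, and so $\tau^\iota_m<\tau_{2M}$. By exchangeability,
$$P(\tau^\iota_{2M}\le\tau_m)\le CM^{-\gamma}.$$
The maps $\pi\circ\iota$ have trivial common kernel, so $|x|\le C\max_\iota|\pi(\iota x)|$. This proves (8).

Apply (7), with $p=4$ and $q=2$, to the diameter of a stage in $\mathbb Z^d$. These diameters are then bounded in $L^4$, which gives the last assertion of (b).

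Next let $F$ be the displacement of $I$ during a stage. By symmetry, each $G^m_j$ has mean zero. Splitting into residue classes and using Doob's inequality gives

$$\Big\|\max_{t\le N}\Big|\sum_{j<t}G^m_j\Big|\Big\|_4\le C\sqrt N\,(1+m)^{3-\gamma/8}.\tag{9}$$

The bound is summable in $m$. So the invariance principle for finitely dependent stationary sequences gives convergence to a Brownian motion with some covariance matrix $\Sigma$.

By (7), the covariances of $\bar F$ at lag $l$ are $O(l^{-3})$. If $\Sigma$ were zero, $E|I_{\tau_t}|^2$ would therefore be bounded, contradicting (1). Finally, the rescaled exit point of $I$ from a large ball converges in law to the exit point of the limit from the unit ball. The second moment matrix of the latter is a positive multiple of $\Sigma$, and it is invariant under the symmetries of $\mathbb Z^d$. Hence $\Sigma=\sigma^2\,\mathrm{Id}$. □

PROOF OF THEOREM 2. Take $D=d$, so that $S=I$. For large $a$ the walk is $k$-admissible, and the preceding proof applies. It remains to show that $\tau_j/j$ converges to a finite constant.

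Consider the steps before time $\min(\tau_m,t)$. Let $\varphi(x)$ be the mean exit time from the current range, starting at $x$, for the Markov chain with the current weights frozen. Then $\varphi(x)=\sum_y\mathsf G(x,y)c_y$, where $\mathsf G$ is the inverse Dirichlet Laplacian and $c_y$ is the total weight at $y$. Bounding $\mathsf G$ by an effective resistance gives
$$\varphi\le\bar\varphi:=2dm^2w(t)/w(0).$$

By the matrix-forest theorem, $\mathsf G(x,y)$ is a ratio of polynomials with nonnegative coefficients, of degree at most one in each weight. So multiplying one weight by $\lambda\ge1$ multiplies $\varphi$ by at most $\lambda^2$. It therefore raises $\varphi$ by at most $2\bar\varphi\log\lambda$. A discovery raises $\varphi$ by at most $\bar\varphi$. Apart from these updates, each step lowers $\varphi(I)$ by 1 in conditional mean.

At most $2dm$ edges are involved. So from any moment on, the conditional mean of the time remaining until $\min(\tau_m,t)$ is at most $Cm^3t^\alpha\log t$. Iterating Markov's inequality gives
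$$P(\tau_m>t)\le2\exp\{-ct^{1-\alpha}/(m^3\log t)\},\qquad t\ge2 .$$
Thus $\|\tau_m\|_2\le Cm^{4/(1-\alpha)}$.

Since $\gamma\ge10^5/(1-\alpha)$, we can apply (7) with $p=1$ to the duration of a stage. The ergodic theorem completes the proof. □

5.3. *The attracting edge.*

PROOF OF THEOREM 3. By [9, 12], the time of attraction $T$ is almost surely finite. Choose integers $M=M_a\to\infty$ with $P(T+2<M)\to1$. Replace $w_a(\cdot)$ by the bounded weight $w_a(\min(\cdot,M))$. This does not change the walk up to the first time that a count reaches $M$.

Take $D=d$. For large $a$ the new walk is $k$-admissible. Stage $j$ of walk $j-m$ has diameter at most $m+1$, so the constants in (6), (7) and (9) do not depend on $a$.

Let $\zeta$ be the first stage in which a count reaches $M$. With probability tending to 1, $\#\mathcal G_1=\zeta+1$ and the attracting edge is traversed in stage $\zeta$. The stage diameters are bounded in $L^4$. So it suffices to find the limit law of $(\zeta,Y_\zeta)$ after scaling.

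As $a\to\infty$, the law of any fixed number of stages converges in total variation to that for simple random walk. Let $F$ be the indicator that a stage raises some count to a value at least $M$. For this $F$ we have $P(G^m_j\neq0)\to0$ for each $m$. By (6) and dominated convergence,

$$\sup_jP(\zeta=j)\to0,\qquad\sup_{s\geq0}\sum_{j\ge s}P(F^0_j\ne F^s_j)\to0 .\tag{10}$$

Also, (7) for the displacement gives

$$\|Y_t-Y_s-Y^s_t\|_4\le C,\qquad 0\le s\le t.\tag{11}$$

Let $\lambda=\lambda_a$ be the least integer with $P(\zeta\ge\lambda)\le e^{-1}$. By (10), $\lambda\to\infty$ and $P(\zeta\ge\lambda)\to e^{-1}$. Put $Z_t=Y_{\lfloor\lambda t\rfloor}/\sqrt\lambda$.

By (9) and the invariance principle for bounded, finitely dependent arrays, $Z$ converges along subsequences to Brownian motions. By (7), the covariance matrix for each $a$ is within $C/\sqrt j$ of $\operatorname{Cov}(Y_j)/j$, uniformly in $a$. So the limiting covariance is that of simple random walk observed at its discovery times. For that walk $\tau_j/j\to1/q_d$. Hence $Z$ converges in law to $\sigma_0B$, where $\sigma_0^2=1/(dq_d)$.

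Define $\Phi(t,z)=E(e^{\mathrm iz\cdot Z_t};\ \zeta\ge\lambda t)$. Restarting at $\lfloor\lambda s\rfloor$ and using (10) and (11), we get
$$\Phi(s+t,z)-\Phi(s,z)\Phi(t,z)\to0 .$$
For $z=0$, this and monotonicity show that $\zeta/\lambda$ converges in law to $\mathcal E$.

Put $\mu=1+\sigma_0^2|z|^2/2$. For $t\le1$, Hölder's inequality and (9) give
$$\limsup_aE\big(|e^{\mathrm iz\cdot Z_t}-1|;\ \zeta<\lambda t\big)\le C_zt^{5/4}.$$
Hence $\limsup_a|\Phi(t,z)-1+\mu t|\le C_zt^{5/4}$. Split a general interval $[0,t]$ into $J$ equal parts, and let $a\to\infty$ and then $J\to\infty$. This gives $\Phi(t,z)\to e^{-\mu t}$.

One more restart yields
$$E\big(e^{\mathrm iz\cdot Z_t};\ t\le\zeta/\lambda<t+h\big)\to e^{-\mu t}(1-e^{-h}).$$
Sum over a grid of mesh $h$, and let $h\to0$, using that $Z$ has a continuous limit. We conclude that $(\zeta/\lambda,Z_{\zeta/\lambda})$ converges in law to $(\mathcal E,\sigma_0B_{\mathcal E})$. □

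REMARK. It is natural to expect Theorems 2 and 3 to hold for all $d\ge3$. Our proof needs most indices to be cuts and also loses large powers in Proposition 13, so this question remains open.
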